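# A bipartite graph whose extremal number is not asymptotic to any $cn^\alpha$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Simonovits conjectured that every bipartite graph $H$ satisfies $\mathrm{ex}(n,H)\sim cn^\alpha$ for some constants $c>0$ and $\alpha$. We disprove this. We construct a bipartite graph $H$ for which $\mathrm{ex}(n,H)/n^{3/2}$ tends to $1/2$ along a sequence of integers $n$ if and only if these integers are asymptotic to powers of $4$. The construction also disproves a conjecture of Conlon on $2$-degenerate $C_4$-free graphs and a conjecture of Hunter, Milojević, Sudakov and Tomon on induced Turán numbers.

## 1. Introduction

Let $\mathrm{ex}(n,H)$ be the largest number of edges in an $H$-free graph on $n$ vertices. The following conjecture goes back to Erdős and Simonovits [9]; see also [7, 10]. It is Problem 713 in [1].

**Conjecture.** For every bipartite graph $H$ with at least two edges there are $c>0$ and $\alpha$ such that $\mathrm{ex}(n,H)/n^\alpha\to c$.

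Such asymptotics are known for $C_4$ (Erdős–Rényi–Sós [8], Brown [3]), and for $K_{2,t}$ and $K_{3,3}$ (Brown, Füredi; see [10]). Every rational number in $[1,2]$ is now known to be the exponent of a finite family [4], and even of a single graph [5]. The analogue of the conjecture for finite families of hypergraphs fails, by the Ruzsa–Szemerédi theorem [16]. To our knowledge, no counterexample was known for graphs, even allowing finite families.

Our starting point is the theorem of Conlon and Lee [6] that a $C_4$-free bipartite graph with degrees at most $2$ on one side has extremal number $O(n^{3/2-\delta})$. Janzer [13] improved $\delta$, and Sudakov and Tomon [19] proved a qualitative analogue for higher degrees. Conlon conjectured that the same bound holds for all $2$-degenerate $C_4$-free bipartite graphs (see [17, Conjecture 1.2]). Without the $C_4$-free assumption, even $O(n^{3/2})$ can fail [15]. We show that this class contains a counterexample to the Erdős–Simonovits conjecture.

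### The construction

Put $L=2\cdot10^6$. Let $J$ be obtained from the complete graph on $\{1,2,3,4\}$ by replacing each edge by a path of length $L$. Let $J_0,J_1$ be its colour classes, with $1,2,3,4\in J_0$. Let $Z_1,Z_2,Z_3$ be the cycles of $J$ corresponding to the Hamilton cycles $1234$, $1243$, $1324$. Every edge of $J$ lies in exactly two of them.

The graph $H^\circ$ consists of:

- two adjacent vertices $z_0,z_1$;
- a *hub* $h$ for each $h\in V(J)$, joined to $z_j$ if $h\in J_j$ (hubs are not joined to each other);
- disjoint copies of $Z_1,Z_2,Z_3$, called *threads*, in which each copy of a vertex $h$ is joined to the hub $h$.

Let $v$ be the copy of the vertex $1$ in the third thread, and let $v^+$ be one of its neighbours in that thread. Put $H^-=H^\circ-vv^+$. Finally, let $H$ be obtained from $H^-$ by adding a new vertex $v'$ joined to $v^+$ and to the hub $1$. Thus the third thread of $H$ is a path from $v$ to $v'$.

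These graphs are connected, bipartite and $C_4$-free. The graph $H$ is also $2$-degenerate. Indeed, the third thread can be peeled from one end. Each remaining thread then has a hub of degree $2$, after whose removal it too can be peeled. What remains is a tree.

**Theorem 1.** We have
$$(1/4-o(1))\,n^{3/2}\le \mathrm{ex}(n,H)\le(1/2+o(1))\,n^{3/2}.$$
Along a sequence of integers $n\to\infty$, the ratio $\mathrm{ex}(n,H)/n^{3/2}$ tends to $1/2$ if and only if the distance from $\log_4n$ to the nearest integer tends to $0$. In particular, there are no $c>0$ and $\alpha$ with $\mathrm{ex}(n,H)\sim cn^\alpha$.

**Theorem 2.** There is $\delta>0$ such that $\mathrm{ex}(n,H^-)\le\mathrm{ex}(n,H^\circ)=O(n^{3/2-\delta})$. However, there are $C_4$-free graphs with $n$ vertices, $\Omega(n^{3/2})$ edges and no induced copy of $H^-$.

The lower bound in Theorem 1, which is its easy part, disproves Conlon's conjecture. Theorem 2 disproves the conjecture of Hunter, Milojević, Sudakov and Tomon [12] that, for connected bipartite $F$, a $K_{s,s}$-free graph with no induced $F$ has $O_{F,s}(\mathrm{ex}(n,F))$ edges. Sheffield [18] suggested looking for such a counterexample among incidence theorems.

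We do not settle the weaker conjecture that one always has $\mathrm{ex}(n,F)=\Theta(n^\alpha)$, nor the conjecture of [6] for degrees $r\ge3$.

### Outline and sources of ideas

In a Desarguesian plane of even order, every copy of $H^-$ closes up to a copy of $H^\circ$. This gives the lower bounds (Section 2).

The main difficulty is that an $H$-free graph might have many $4$-cycles, and hence far more edges than a projective plane provides. Sections 3–5 exclude this. We find $H^\circ$ so robustly that a $4$-cycle can be placed at $v$ to supply the vertex $v'$.

Section 6 shows that an $H$-free graph with $(1/2-o(1))n^{3/2}$ edges gives rise to a group of exponent $2$ and order $(1+o(1))\sqrt n$. This is an approximate relative of Gleason's theorem on Fano planes [11].

The division according to the number of $4$-cycles follows the spirit of [6]. Fixing the edge $z_0z_1$ comes from the cube theorem of [9]. Auxiliary graphs on tuples with few conflicts were used by Janzer [14]. Lemma 4 is a weighted variant of Tomon's results on robust subdivisions [20] and uses his maximal subgraphs. Lemma 8 is related to the ladder arguments of [2]. Geometries of different characteristics also feature in the counterexample to the compactness conjecture [15]. Our proofs use only standard inequalities and the basic properties of polarity graphs.

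**Conventions.** Paths and walks are ordered, and a $k$-path or $k$-walk has $k$ edges. We write $\mathrm{cod}(u,u')$ for the number of common neighbours of $u,u'$, and $\hom(C_4,G)$ for the number of closed $4$-walks in $G$. A $2$-path is *ambiguous* if its ends have another common neighbour. An $n$-vertex graph has at most $n^2$ unambiguous $2$-paths. Unmarked logarithms have base $2$.

## 2. Planes of even order

The polarity graph $ER_q$ has the points of $PG(2,q)$ as vertices, two distinct points being adjacent when they are orthogonal. It is $C_4$-free, with $q^2+q+1$ vertices and $q(q+1)^2/2$ edges [3, 8].

**Lemma 3.** If $q$ is a power of $2$, then $v$ and $v^+$ are adjacent in every copy of $H^-$ in $ER_q$. Hence $ER_q$ contains no induced $H^-$ and no $H$.

*Proof.* Regard the vertices in the colour class of $z_0$ as points, and replace the others by their polar lines. Choose affine coordinates in which $z_1$ is the line at infinity and $z_0$ is the vertical direction.

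A hub $h\in J_0$ is then a line $X=c_h$, and a thread vertex over it is a point $(c_h,\gamma)$. A hub $h'\in J_1$ is a slope $c_{h'}$, and a thread vertex over it is a line $Y=c_{h'}X+\gamma'$. These two thread vertices are incident exactly when
$$\gamma+\gamma'+c_hc_{h'}=0.$$
Sum the left side over all thread edges of $H^\circ$. Every term occurs twice, so the sum is zero. The equation for $vv^+$ therefore follows from the others.

In a copy of $H$, both $v$ and $v'$ would be adjacent to $v^+$ and to the hub $1$, giving a $4$-cycle. ∎

Let $q$ be the least power of $2$ with $q\ge\sqrt n$. A random $n$-vertex subset of $ER_q$ spans on average $(1+o(1))n^2/(2q)\ge(1/4-o(1))n^{3/2}$ edges. If $n=(1+o(1))4^k$, then adding or deleting $o(n)$ vertices of $ER_{2^k}$ gives $(1/2-o(1))n^{3/2}$ edges. This proves all the lower bounds in Theorems 1 and 2.

## 3. An embedding criterion

Fix $\varepsilon=10^{-4}$ and $\eta=10^{-3}$. Our choice of $L$ ensures that $4\mid L$ and $(1-\varepsilon/4)^{L/4}\le\varepsilon/15$.

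**Lemma 4.** There is a constant $c_0$ with the following property. Let $\Gamma$ be a nonempty bipartite graph with parts $\Sigma_0,\Sigma_1$. Suppose that:

- each vertex $\sigma$ has a set $V_\sigma$ of at most four objects and a weight $s(\sigma)\ge1$;
- no object belongs to $V_\tau$ for more than $s(\sigma)$ neighbours $\tau$ of $\sigma$;
- each edge $\sigma\tau$ is labelled by an object outside $V_\sigma\cup V_\tau$;
- $e(\Gamma)\ge c_0\big(\sum_\sigma s(\sigma)\big)^{1+\varepsilon}$.

Then there is a homomorphism $\psi:J\to\Gamma$ with $\psi(J_0)\subseteq\Sigma_0$ such that the sets $V_{\psi(h)}$ are pairwise disjoint and contain no label of an edge of $\psi(J)$.

*Proof.* Write $s(U)=\sum_{\sigma\in U}s(\sigma)$. Replace $\Gamma$ by an induced subgraph maximising $e(U)/s(U)^{1+\varepsilon}$. Let it have $m$ edges and total weight $W$. Then
$$e(U)\le m\,(s(U)/W)^{1+\varepsilon}\qquad\text{for all }U.$$
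Deleting one vertex shows that $\deg\sigma\ge\lambda s(\sigma)$, where $\lambda=m/W\ge c_0W^\varepsilon$. Put $\pi(\sigma)=\deg(\sigma)/2m$, so that $\pi(\sigma)\ge s(\sigma)/2W$. It follows that
$$2e(U)\le4\pi(U)^\varepsilon\sum_{\sigma\in U}\deg\sigma\qquad\text{for all }U.\tag{1}$$

*Step 1: the random walk spreads out.* Let $P$ be the simple random walk operator, and take norms in $L^2(\pi)$. We claim that if $f$ is supported on a set $S$ with $\pi(S)\le a\le1$, then
$$\|Pf\|\le9a^{\varepsilon/4}\|f\|.\tag{2}$$

Let $U$ consist of $S$ and all $\tau$ having at least $\sqrt a\deg\tau$ neighbours in $S$. Then $\pi(U)\le2\sqrt a$. Put $\theta=8a^{\varepsilon/2}$. Using (1) to remove vertices one at a time, orient $\Gamma[U]$ so that each $\sigma$ has outdegree at most $\theta\deg\sigma$.

Now $2m\langle g,Pf\rangle=\sum g(\tau)f(\sigma)$, summed over adjacent pairs $(\tau,\sigma)$ with $\sigma\in S$. Split the pairs into three classes: those with $\tau\notin U$, those oriented $\tau\to\sigma$, and those oriented $\sigma\to\tau$. In each class, one of the two coordinates takes each value $\omega$ at most $\theta\deg\omega$ times, and the other at most $\deg\omega$ times. By Cauchy–Schwarz, each class contributes at most $2m\sqrt\theta\,\|f\|\|g\|$. This proves (2).

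Suppose $f\ge0$ has mean $1$ and $\|f\|^2=R$. The set $\{f>\sqrt R\}$ has measure at most $R^{-1/2}$. Splitting $f$ along this set and using (2) gives
$$\|Pf\|\le R^{1/4}+9R^{1/2-\varepsilon/8},\qquad\text{so}\qquad\|Pf\|^2\le100R^{1-\varepsilon/4}.$$
Iterate this $L/4$ times, starting from $f_\sigma=1_\sigma/\pi(\sigma)$, which has $\|f_\sigma\|^2\le2W$. We obtain
$$\|P^{L/4}f_\sigma\|^2\le M:=2\cdot100^{4/\varepsilon}W^{\varepsilon/15}.$$
Hence the symmetric kernels $p_j(\sigma,\tau)=\langle f_\sigma,P^jf_\tau\rangle=P^j(\sigma,\tau)/\pi(\tau)$ are at most $M$ for all $j\ge L/2$.

*Step 2: counting.* Give each homomorphism $\psi:J\to\Gamma$ the mass
$$\prod_{h\in V(J)}\pi(\psi(h))\prod_{hh'\in E(J)}p_1(\psi(h),\psi(h')).$$
Consider those with $\psi(J_0)\subseteq\Sigma_0$, and sum out all vertices except the four branch vertices and the six midpoints of the paths. Their total mass is $2^{-10}$ times the expectation of a product of twelve factors $p_{L/2}$, where the ten vertices are sampled independently from $2\pi|_{\Sigma_0}$.

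Each factor has mean $2$. By two applications of Jensen's inequality, the product over all $24$ branch–midpoint pairs has mean at least $2^{24}$. The twelve extra factors are each at most $M$, so the total mass is at least $M^{-12}$.

A homomorphism fails the conclusion only if some $V_{\psi(h)}$ meets the set of another vertex of $J$, or contains the label of an edge of $J$ not incident with $h$. There are at most $72L^2$ choices of $h$ and the other vertex or edge. Fix one.

Both lie in the subdivision of some spanning tree of $K_4$. Summing out the other three paths costs a factor of at most $M^3$ and leaves the law of a random walk indexed by a tree. Expose the other vertex or edge first, and then the path towards $h$. At the last step, any given object enters $V_{\psi(h)}$ with probability at most $1/\lambda$.

Thus the failing homomorphisms have total mass at most $288L^2M^3/\lambda$. This is less than $M^{-12}$ if $c_0$ is large enough. ∎

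A *hexagon* in a graph $G$ is a $6$-cycle labelled $(z_0,x_0,y_0,y_1,x_1,z_1)$. Its *base* is $(x_0,z_0,z_1,x_1)$ and its *rung* is $(y_0,y_1)$. A *spare* for one of its vertices is a vertex of $G$ off the hexagon that is adjacent to both hexagon-neighbours of that vertex.

For a family of hexagons, a *$j$-state* is a tuple $(z_0,z_1,x_j,y^1,y^2,y^3)$ such that, for each $i$, some member has the entries $z_0,z_1,x_j$ and has $y_j=y^i$.

**Lemma 5.** Let $G$ be an $H$-free graph on $n$ vertices. Let $\mathcal C$ be a nonempty family of hexagons, all having a spare for $y_0$ or all having a spare for $y_1$. Suppose $\mathcal C$ has at most $B$ bases and at most $S_j$ $j$-states. For each position $w\in\{x_0,y_0,y_1,x_1\}$, suppose that any choice of the other five entries lies in at most $t_w$ members. If $|\mathcal C|\ge20B(t_{y_0}+t_{y_1})$, then
$$\frac{|\mathcal C|^3}{B^2}\le O(n^\eta)\sum_{j=0}^1S_{1-j}\,t_{y_j}^2(t_{x_j}+t_{y_j}).$$

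*Proof.* By symmetry, assume that the spares are for $y_0$, and fix one for each member. Call a base together with an ordered triple of its rungs *admissible* if the rungs are disjoint and the first two avoid the spare of the third.

At least half the members have a base with $r\ge|\mathcal C|/2B$ rungs. Each vertex lies in at most $t_{y_0}+t_{y_1}\le r/10$ rungs of such a base. Choosing the third rung first gives at least $r^3/4$ admissible triples on this base. There are therefore at least $|\mathcal C|^3/(32B^2)$ admissible configurations.

For each $(z_0,z_1)$, form a bipartite graph $\Gamma$ between the $0$-states and the $1$-states beginning with $(z_0,z_1)$. Each admissible configuration gives an edge between its two states, labelled by the spare of its third rung. For a $j$-state $\sigma$, put $V_\sigma=\{x_j,y^1,y^2,y^3\}$.

Fix a $(1-j)$-state and a vertex $u$ of $G$. At most $t_{y_j}^3$ neighbours of the state have $x_j=u$. For each $i$, at most $t_{x_j}t_{y_j}^2$ neighbours have $y^i=u$. So we may give this state the weight
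$$\min\{n^4,\ 3t_{y_j}^2(t_{x_j}+t_{y_j})\}.$$
The total weight $W$ of $\Gamma$ is at most $2n^8$.

A homomorphism $\psi$ as in Lemma 4 would give a copy of $H$. Send the hub $h$ to the $x$-entry of $\psi(h)$, send its copy in thread $i$ to the entry $y^i$, and send $v'$ to the label of the edge corresponding to $vv^+$. Hence $e(\Gamma)\le c_0W^{1+\varepsilon}=O(n^\eta W)$. Summing over $(z_0,z_1)$ completes the proof. ∎

## 4. An $H$-free graph has few ambiguous paths

In this section we consider sequences of $n$-vertex graphs with $n\to\infty$, passing to subsequences when convenient. We write $A\lesssim B$ for $A\le n^{o(1)}B$, and put $\Delta=\sqrt n$.

We use the sparsity condition
$$e(U)\le K|U|^{3/2}\qquad\text{for all }U\subseteq V(G).\tag{3}$$
Let $X,Y$ be disjoint vertex sets. Splitting the larger into pieces no bigger than the smaller, we get from (3) that
$$e(X,Y)\le6K\big(|X||Y|^{1/2}+|Y||X|^{1/2}\big).\tag{4}$$
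Consequently, if $|X|\le b$ and every vertex of $Y$ has at least $t\ge12K\sqrt b$ neighbours in $X$, then
$$|Y|t^2\le144K^2b^2.\tag{5}$$

**Proposition 6.** There is no sequence of $H$-free graphs that satisfy (3) with $K\lesssim1$, have maximum degree $\lesssim\Delta$, and have $\gtrsim n^2$ ambiguous $2$-paths.

Suppose that $G$ is such a sequence. A $4$-cycle survives in a random bipartition with probability $1/8$, so we may assume that $G$ is bipartite. The next three lemmas concern this $G$. The first shows that $G$ must have many $4$-cycles, and the other two show that it cannot.

**Lemma 7.** Let $F\subseteq G$ and $N,d,D\ge1$. Suppose that $F$ has $\lesssim N$ vertices, maximum degree $\lesssim d$, and $\hom(C_4,F)\lesssim Nd^2D$. Suppose also that either

(a) $e(F)\gtrsim Nd$, and some vertex of $G$ outside $F$ is adjacent to all of one side of $F$; or

(b) $F=G$, $N=n$ and $d=\Delta$.

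Then $d^7\lesssim n^\eta N^3D^3$.

*Proof.* We may assume that $d^7\ge n^\eta N^3D^3$. Thus $d\ge n^{\eta/7}$ and $ND\le d^{7/3}$.

*Cleaning.* Delete from $F$ every edge that begins more than $\lambda dD$ closed $4$-walks. This removes $\lesssim Nd/\lambda$ edges. For a suitable $\lambda\lesssim1$, at least half the edges survive in case (a), and at least half the ambiguous $2$-paths of $G$ survive in case (b). Ambiguity and spares will always refer to $G$.

For every remaining edge $uw$ and every $a\ge1$, we now have
$$\big|\{u'\in N_F(w):\mathrm{cod}_F(u,u')\ge Da/2\}\big|\lesssim d/a.\tag{6}$$

*Finding hexagons.* The number of closed $6$-walks with a repeated vertex is $\lesssim d\hom(C_4,F)\lesssim d^{16/3}$.

In case (a), the largest adjacency eigenvalue is $\gtrsim d$, so there are $\gtrsim d^6$ closed $6$-walks and hence $\gtrsim d^6$ hexagons. In each of them, one of any two consecutive vertices has a spare, namely the outside vertex.

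In case (b), let $r(y)$ count the surviving ambiguous paths ending at $y$. Since $r(y)\lesssim d\deg_F(y)$, the number of $3$-walks beginning with an ambiguous path is
$$\sum_y r(y)\deg_F(y)\gtrsim\frac1d\sum_y r(y)^2\gtrsim d^5.$$
Pairing such walks with the same ends and using Cauchy–Schwarz gives $\gtrsim d^6$ hexagons in which $x_0y_0y_1$ is ambiguous.

For each ambiguous path, fix a second common neighbour of its ends. If this vertex lies on the hexagon, it is $z_0$ or $x_1$. The two remaining vertices then form an edge between two prescribed neighbourhoods, for which (3) allows $\lesssim d^{3/2}$ choices. This accounts for only $\lesssim nd^{7/2}=d^{11/2}$ hexagons. So $\gtrsim d^6$ hexagons have a vertex with a spare.

*Choosing a labelling.* For each position $w$ of a hexagon, let $a_w\in\{1,2,4,\dots\}$ be least such that the two hexagon-neighbours of $w$ have codegree at most $Da_w$ in $F$. Among the hexagons just found, take a family $\mathcal C$ of size $\gtrsim d^6$ on which all the $a_w$, and the set of positions having a spare, are constant.

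Rotate the labels so that $a_{z_0}$ is the largest $a_w$. Then reflect about $z_0$ if necessary so that $a_{z_1}a_{x_1}\ge a_{x_0}a_{y_0}$. These choices give, for $j=1$ and $j=0$ respectively,
$$a_{y_j}^2(a_{x_j}+a_{y_j})\lesssim a_{z_{1-j}}^3a_{x_{1-j}}^3.\tag{7}$$

Suppose that neither $y_0$ nor $y_1$ has a spare. Then we are in case (b), and $\mathrm{cod}(x_0,y_1)\le3$. Counting the paths $x_0z_0z_1x_1y_1$ using (6) gives $d^6\lesssim nd^4/a_{z_0}$. Hence all $a_w\lesssim1$, and (7) holds under every labelling. We then relabel so that $y_0$ has a spare.

In every case, therefore, (7) holds, $a_w\lesssim a_{z_0}$ for all $w$, and $y_0$ or $y_1$ has a spare.

*Applying Lemma 5.* By (6), we can take
$$B\lesssim\frac{Nd^3}{a_{z_0}a_{z_1}},\qquad S_j\lesssim\frac{Nd^5}{a_{z_j}a_{x_j}^3},\qquad t_w=Da_w.$$
The size condition holds because $|\mathcal C|/B\gtrsim d^3a_{z_0}/N\ge d^{2/3}Da_{z_0}$. Lemma 5 and (7) now give
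$$\frac{d^{12}a_{z_0}^2a_{z_1}^2}{N^2}\lesssim n^\eta Nd^5D^3\,(a_{z_0}^2+a_{z_1}^2),$$
which implies the conclusion. ∎

**Lemma 8.** Let $Q$ be the number of labelled $4$-cycles of $G$ in which both diagonal pairs have codegree between $4$ and $t=\Delta^{0.44}$. Then $Q\lesssim n\Delta^{2.331}$.

*Proof.* Assume that $Q\ge n\Delta^2$. A *page* on an ordered edge $x_0x_1$ is a pair $(y_0,y_1)$ such that $x_0y_0y_1x_1$ is one of these cycles. A vertex lies in at most $t$ pages on a given edge.

Two disjoint pages $(y_0,y_1)$ and $(z_0,z_1)$ on the same edge form a hexagon. By Cauchy–Schwarz, the family $\mathcal C$ of these hexagons satisfies
$$|\mathcal C|\ge\frac{Q^2}{2e(G)}-2tQ\gtrsim\frac{Q^2}{n\Delta}.$$
Each has a spare for $y_0$, since at most three common neighbours of $x_0,y_1$ lie on the hexagon.

In Lemma 5 we may take $B=Q$ and $S_j\lesssim n\Delta^5$. We may take every $t_w=t$, since each of $x_0,y_0,y_1,x_1$ is a common neighbour of a diagonal pair of the cycle $x_0y_0y_1x_1$. The size condition holds because $|\mathcal C|/Q\gtrsim\Delta$. Thus
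$$Q^4/(n\Delta)^3\lesssim n^{1+\eta}\Delta^5t^3,$$
and so $Q\lesssim n^{1+\eta/4}\Delta^2t^{3/4}=n\Delta^{2.3305}$. ∎

**Lemma 9.** For large $n$, the following holds for every vertex $u$ and every $t\ge\Delta^{0.44}$. The set $Y=\{u'\ne u:t\le\mathrm{cod}(u,u')<2t\}$ satisfies $|Y|t^2\le\Delta^{2.33}$.

*Proof.* Suppose not. Applying (5) to $N(u)$ shows that $t\lesssim\Delta^{1/2}$.

By dyadic pigeonholing, there are $b$ and $X\subseteq N(u)$ such that each vertex of $X$ has between $b$ and $2b$ neighbours in $Y$, and $|X|b\gtrsim|Y|t$. Since $|X|\lesssim\Delta$, we get $b\gtrsim\Delta^{1.33}/t$. In particular $b>t$.

Let $F_0=G[X,Y]$. For $x\in X$ we have $\sum_{x'\ne x}\mathrm{cod}_{F_0}(x,x')\le4bt$. Use this bound for codegrees below $12K\sqrt{2b}$, and apply (5) to $N_{F_0}(x)$ for each larger dyadic range. This gives
$$\sum_{x'\ne x}\mathrm{cod}_{F_0}(x,x')^2\lesssim b^{3/2}t+b^2.$$
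So $F_0$ has $\lesssim|X|(b^{3/2}t+b^2)$ four-cycles.

Keep each vertex of $Y$ independently with probability $t/b$. By the Chernoff and Markov inequalities, some outcome $F$ has the following properties: it has $\lesssim|X|$ vertices, all degrees in $X$ lie in $[t/2,4t]$, and it has $\lesssim|X|t^2(1+t/\sqrt b)$ four-cycles. Degrees in $Y$ are below $2t$, so $F$ has $\lesssim|X|t^2$ degenerate closed $4$-walks.

The vertex $u$ lies outside $F$ and is adjacent to all of $X$. Apply Lemma 7(a) with
$$N=|X|\lesssim\Delta,\qquad d=t,\qquad D=1+t/\sqrt b\lesssim1+t^{3/2}\Delta^{-0.665}.$$
It gives $t^7\lesssim\Delta^{3.002}+t^{4.5}\Delta^{1.007}$. This is impossible, because $t^7\ge\Delta^{3.08}$ and $t^{2.5}\ge\Delta^{1.1}$. ∎

*Proof of Proposition 6.* There are $\lesssim n\Delta^2$ closed $4$-walks that are degenerate or have a diagonal of codegree at most $3$. The others are counted by Lemma 8, or by Lemma 9 summed over $u$ and dyadic $t$. Hence $\hom(C_4,G)\lesssim n\Delta^{2.331}$. Lemma 7(b), with $D=\Delta^{0.331}$, gives $\Delta^7\lesssim\Delta^{6.995}$, a contradiction. ∎

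## 5. The upper bounds

Suppose that $G$ satisfies (3), with any $K$. At most $2n/\lambda$ vertices have degree above $\lambda K\sqrt n$. By (3) and (4),
$$\text{these vertices meet }O(Kn^{3/2}\lambda^{-1/2})\text{ edges.}\tag{8}$$

**The order of magnitude.** Suppose that $\mathrm{ex}(n,H)/n^{3/2}$ is unbounded. Passing to subgraphs that maximise $e(U)/|U|^{3/2}$, we obtain $H$-free graphs with $Kn^{3/2}$ edges that satisfy (3), where $K\to\infty$ and hence $n\to\infty$.

Delete the edges in (8) with $\lambda=\log n$, and then keep each edge independently with probability $1/K$. With high probability, the result has $(1-o(1))n^{3/2}$ edges, has maximum degree at most $2\sqrt n\log n$, and satisfies (3) with $6\log n$ in place of $K$. For the last assertion, Chernoff's inequality bounds the failure probability for a given $U$ by $n^{-6|U|}$, and we take a union bound.

By convexity this graph has at least $(4-o(1))n^2$ two-paths, of which at most $n^2$ are unambiguous. This contradicts Proposition 6. Hence $\mathrm{ex}(n,H)=O(n^{3/2})$.

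**The constant.** Every $H$-free graph now satisfies (3) with an absolute constant $K$. By (8), deleting $o(n^{3/2})$ edges makes its maximum degree $O(\sqrt n\log n)$. By Proposition 6, the remaining graph has $o(n^2)$ ambiguous $2$-paths. Therefore
$$\sum_u\deg(u)^2\le(1+o(1))n^2.\tag{9}$$
Cauchy–Schwarz gives $\mathrm{ex}(n,H)\le(1/2+o(1))n^{3/2}$.

**Proof of Theorem 2.** In Lemma 5, spares serve only to embed $v'$. For $H^\circ$-free graphs, that lemma therefore holds with no assumption on spares: give every edge of $\Gamma$ a dummy label. In Section 4, ambiguity serves only to provide spares. So, for $H^\circ$-free graphs, Proposition 6 holds with "ambiguous $2$-paths" replaced by "$2$-paths".

As above, it follows that $\mathrm{ex}(n,H^\circ)=O(n^{3/2})$. If there were no power saving, some sequence of $H^\circ$-free graphs would have $\gtrsim n^{3/2}$ edges. Applying (8) with a suitable $\lambda\lesssim1$ retains half the edges and makes the maximum degree $\lesssim\sqrt n$. The resulting graphs have $\gtrsim n^2$ two-paths, a contradiction. Together with Section 2, this proves Theorem 2. ∎

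## 6. Near-equality forces a power of two

It remains to show that if a sequence of $H$-free graphs $G$ has $(1/2-o(1))n^{3/2}$ edges, then $q=\lceil\sqrt n\rceil$ is asymptotic to a power of $2$.

### 6.1 Recognising a group

Let $\rho(g,g')$ be the proportion of points at which two permutations of $[q]$ differ. This metric is invariant under left and right multiplication. Call a set of permutations *separated* if its distinct members are at distance at least $1/2$.

Given a nonempty separated set $\mathcal A$, call a permutation $g$ *$\gamma$-stable* if $\rho(ga,\mathcal A)\le\gamma$ for at least $(1-\gamma)|\mathcal A|$ elements $a\in\mathcal A$. The next lemma is a metric version of the standard argument that a set with very small doubling is close to a coset.

**Lemma 10.** Let $\delta\le1/100$. Let $\mathcal A,\mathcal B$ be nonempty separated sets with $|\mathcal B|\ge(1-\delta)|\mathcal A|$. Suppose that every $b\in\mathcal B$ is $\delta$-stable and satisfies $\rho(b^2,1)\le\delta$. Then $|\mathcal A|=(1+O(\delta))2^k$ for some integer $k$.

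*Proof.* For $\gamma<1/4$, a $\gamma$-stable $g$ induces a partial injection of $\mathcal A$, sending $a$ to the element within $\gamma$ of $ga$. It follows that $g^{-1}$ is $\gamma$-stable, and that stability parameters add under multiplication.

Consider two $5\delta$-stable permutations. The domains of their partial injections intersect. If the injections agree somewhere, the permutations are at distance at most $10\delta\le0.1$. If they disagree somewhere, the distance is at least $1/2-10\delta\ge0.4$.

Thus being within distance $0.1$ is an equivalence relation on the $5\delta$-stable permutations. Inequivalent ones induce injections that agree nowhere, so there are at most $|\mathcal A|/(1-5\delta)$ classes. In particular, $\mathcal B$ meets more than three quarters of the classes.

Let $\mathcal G$ be the set of classes containing a $2\delta$-stable permutation. If $g,h$ are $2\delta$-stable, then $gh\mathcal B$ is a separated set of $5\delta$-stable permutations, so it meets some class that $\mathcal B$ also meets. Hence $gh$ is equivalent to $b'b^{-1}$ for some $b,b'\in\mathcal B$, and this permutation is $2\delta$-stable.

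We may therefore define $[g][h]=[gh]$ on $\mathcal G$, using $2\delta$-stable representatives. Changing representatives or rebracketing a triple product moves the result by at most $0.2$, and so preserves its class. Thus $\mathcal G$ is a group, of order $(1+O(\delta))|\mathcal A|$.

The set $I=\{g\in\mathcal G:g^2=1\}$ contains more than three quarters of $\mathcal G$. Each $g\in I$ commutes with every element of $I\cap gI$, which is more than half of $\mathcal G$, so $g$ is central. Since $I$ generates $\mathcal G$, this group is an elementary abelian $2$-group. ∎

### 6.2 Coordinates

Clean $G$ as in Section 5. By (9), $\sum_u(\deg u-\sqrt n)^2=o(n^2)$. After deleting $o(n^{3/2})$ further edges, we may assume that all degrees are at most $q$. Almost all degrees are $(1-o(1))q$, and there are $o(q^4)$ ambiguous $2$-paths.

Call a walk *clean* if every two consecutive edges form an unambiguous $2$-path. There are $(1-o(1))q^5$ clean $3$-walks, so almost every vertex starts $(1-o(1))q^3$ of them. Choose an edge $z_0z_1$ joining two such vertices.

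Let $Y_j$ be the set of ends of clean $2$-walks from $z_j$, with $N(z_0)\cup N(z_1)$ removed. It contains all but $o(n)$ vertices. For $y\in Y_j$, call the unique common neighbour $h_j(y)$ of $y$ and $z_j$ the *hub* of $y$. It is neither $z_0$ nor $z_1$. The map $h_j$ splits $Y_j$ into at most $q$ *fibres*, each of size at most $q$.

Call an ordered edge $(y_0,y_1)\in Y_0\times Y_1$ *real* if both walks $z_j\,h_j(y_j)\,y_j\,y_{1-j}$ are clean. Clean $3$-walks from $z_j$ have distinct last ordered edges, so there are $(1-o(1))q^3$ real edges. The real edges between any two fibres form a matching.

Regard the two sides as disjoint. Add dummy hubs, vertices and edges until each side has exactly $q$ fibres of size $q$, and any two fibres on opposite sides are joined by a perfect matching. Call the resulting $q$-regular bipartite graph $\Lambda$. Its vertices on side $0$ are *points*, and those on side $1$ are *lines*. Almost all its edges are real.

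Call a pair of distinct points *regular* if it has exactly one common neighbour in $\Lambda$. There are $q^4$ two-walks between points. Almost all of them are real and clean in $G$, and these have distinct pairs of ends. Hence almost all pairs of points are regular, and almost all $2$-walks between points have regular ends.

Below, "asymptotically" means up to total variation distance $o(1)$. We will use two consequences of the last paragraph.

- Two independent uniform points are with high probability joined by a unique $2$-walk, and this walk is asymptotically uniform.
- The points visited by a random walk of bounded length, started at a uniform point, are asymptotically independent and uniform.

A *hub-walk* is a sequence of hubs on alternating sides. It has a unique lift to $\Lambda$ from each vertex of its first fibre. Identify every fibre with $[q]$. The lifts then define a permutation of $[q]$, the *transport* of the hub-walk. We compose permutations from left to right.

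For a regular pair $p,p'$, let $\tau(p,p')$ be the transport along the hubs of the $2$-walk from $p$ to $p'$. For other pairs put $\tau(p,p')=1$. Thus $\tau(p',p)=\tau(p,p')^{-1}$. For random permutations, write $g\approx g'$ if $\mathbb E\rho(g,g')\to0$.

### 6.3 A random attempt to embed $H$

We assign hubs to the vertices of $J$, and construct the threads, in three steps.

1. For the path $12$ of $J$, choose a uniform hub-walk of length $L$ starting on side $0$. Choose two independent uniform lifts, one from $a_1$ to $a_2$ and one from $b_1$ to $b_2$. Independently do the same for the path $34$, obtaining $a_3,a_4,b_3,b_4$.
2. Between each of the pairs $(a_2,a_3)$, $(a_4,a_1)$, $(b_2,b_4)$, $(b_1,b_3)$, insert $L/2-1$ new independent uniform points. Join consecutive points by their unique $2$-walks, which exist with high probability. These four *connecting walks* complete the first two threads and assign hubs to the rest of $J$.
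3. Lift the closed hub-walk along $Z_3$, starting from a uniform point in the fibre over the vertex $1$. This gives the third thread, with ends $v,v'$.

**Claim.** With high probability this defines a homomorphism $H\to G$ that is injective, except that $v$ and $v'$ may coincide.

*Proof.* Every edge in Steps 1 and 2 is asymptotically uniform in $\Lambda$. So is every edge in Step 3, being uniform in the matching between an asymptotically uniform pair of fibres. Hence all edges are real with high probability.

By construction, thread vertices then differ from hubs, and both differ from $z_0,z_1$. Two thread vertices over the same vertex of $J$, other than the pair $v,v'$, coincide with probability $1/q+o(1)$.

Now let $y,y'$ be thread vertices over different vertices of $J$. We show that, possibly after swapping their names,
$$\text{the hub of }y'\text{ is asymptotically uniform and independent of }y.\tag{10}$$
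This suffices. If $y$ and $y'$ coincide in $G$, or their hubs do, then the hub of $y'$ takes one of at most two values determined by $y$.

First suppose that both vertices lie in the first two threads.

- If both come from Step 1, then (10) is immediate.
- Suppose one is an inserted point. The other is either independent of it, or is next to it on a connecting walk, in which case the two form an asymptotically uniform edge. Either way (10) holds.
- Otherwise, since $L/2\ge3$, we can name them so that $y'$ is the line joining a point $p'$ to an inserted point $p$ on which $y$ does not depend. Exposing $p$ last makes $y'$ asymptotically a uniform neighbour of $p'$, which gives (10).

In particular, the hubs at any two vertices of $J$ are asymptotically independent and uniform. A vertex $y$ of the third thread is uniform in its fibre given all the hubs, so (10) holds for it too. ∎

Since $G$ is $H$-free, $v=v'$ with high probability. In other words, the transport $g$ around $Z_3$, in the direction $1,3,2,4,1$, satisfies
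$$g\approx1.\tag{11}$$

### 6.4 Extracting the group

Let $p_0,p_1,p_2$ be the first three points of the connecting walk from $b_1$ to $b_3$. Replace $p_1$ by a new independent uniform point $o$. Relation (11) holds both before and after the replacement. Cancelling the unchanged factors gives
$$\tau(p_0,p_1)\tau(p_1,p_2)\approx\phi(p_0)^{-1}\phi(p_2),\qquad\text{where }\phi(p)=\tau(o,p).\tag{12}$$
Here $o,p_0,p_1,p_2$ are independent uniform points.

On each walk of length $L$ in Steps 1 and 2, any three consecutive points are asymptotically independent and uniform, and they are independent of $o$. Since $4\mid L$, relation (12) telescopes. So the transport along such a walk from $p$ to $p'$ is $\approx\phi(p)^{-1}\phi(p')$.

The two lifts over the path $12$ have the same transport, and so do the two lifts over $34$. Hence
$$\alpha:=\phi(b_1)\phi(a_1)^{-1}\approx\phi(b_2)\phi(a_2)^{-1},\qquad\beta:=\phi(b_3)\phi(a_3)^{-1}\approx\phi(b_4)\phi(a_4)^{-1}.\tag{13}$$
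Going around $Z_3$, we obtain
$$\begin{aligned}g&\approx\phi(b_1)^{-1}\phi(b_3)\cdot\phi(a_3)^{-1}\phi(a_2)\cdot\phi(b_2)^{-1}\phi(b_4)\cdot\phi(a_4)^{-1}\phi(a_1)\\&\approx\phi(b_1)^{-1}\,\beta\alpha^{-1}\beta\,\phi(a_1).\end{aligned}$$
Conjugating by $\phi(b_1)$ and using (11) gives
$$(\beta\alpha^{-1})^2\approx1.\tag{14}$$

Call a point $p$ *sound* if $(o,p)$ is regular and at least half of the $q$ lifts of the corresponding hub-walk have regular ends. A uniform point independent of $o$ is sound with high probability. For a hub $x$ on side $0$, put
$$\mathcal A_x=\{\phi(p):p\text{ is a sound point in the fibre of }x\}.$$

Distinct sound points $p,p'$ in one fibre are reached from $o$ through different middle hubs. Wherever $\phi(p)$ and $\phi(p')$ agree, we therefore get two different $2$-walks with the same ends, and these ends are not regular. Thus $\rho(\phi(p),\phi(p'))\ge1/2$, and $\mathcal A_x$ is separated.

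By (13), $\alpha\phi(a_2)\approx\phi(b_2)$. The point $b_2$ lies in the fibre of $a_2$ and is sound with high probability. Moreover, $a_2$ is asymptotically uniform and independent of $(o,a_1,b_1)$. So, for a new independent uniform point $p$ with hub $x$,
$$\mathbb E\,\rho(\alpha\phi(p),\mathcal A_x)\to0,$$
where the distance to an empty set is taken to be $1$. The same holds for $\beta$.

By Markov's inequality and (14), there is $\delta=o(1)$ such that, with high probability over $(o,x,a_1,b_1,a_3,b_3)$:

- $(1-\delta)q\le|\mathcal A_x|\le q$;
- $\alpha$ and $\beta$ are $\delta$-stable with respect to $\mathcal A_x$;
- $b_3$ is sound and $\rho((\beta\alpha^{-1})^2,1)\le\delta$.

Fix $o,x,a_1,b_1,a_3$ so that these statements hold for $(1-o(1))q$ choices of $b_3$ in the fibre of $a_3$. The corresponding permutations
$$\beta\alpha^{-1}=\phi(b_3)\,\phi(a_3)^{-1}\alpha^{-1}$$
form a separated set $\mathcal B$ of size $(1-o(1))q$. Each is $2\delta$-stable and has its square within $\delta$ of the identity.

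Lemma 10, applied with a parameter tending to zero, gives $q=(1+o(1))2^k$ for some integers $k$. Hence $n=(1+o(1))4^k$. Together with Sections 2 and 5, this proves the characterisation in Theorem 1.

Finally, $\mathrm{ex}(n,H)/n^{3/2}$ tends to $1/2$ along $n=4^k$, whereas its upper limit along $n=2\cdot4^k$ is strictly less than $1/2$. So $\mathrm{ex}(n,H)$ is not asymptotic to any constant multiple of a power of $n$. ∎
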